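\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\Kb}{\overline{K}}

\begin{document}

\title[Rational homology of amenable torsion groups]{On the rational homology of amenable torsion groups}
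\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime. We construct a two-generated, residually finite, amenable $p$-group whose Schur multiplier maps onto $\ZZ$. Thus amenable torsion groups need not be rationally acyclic, and an amenable group can be periodic modulo its centre and still contain a commutator of infinite order. The group is obtained as a quotient of a Fuchsian group in which the fundamental class survives. We use it to construct a finitely generated amenable $p$-group whose rational homology is infinite-dimensional in every degree $n\geq 2$. In particular, $K_1$ of the C*-algebra of an amenable torsion group can have infinite rank.
\end{abstract}

\maketitle

\section{Introduction}

A torsion group (or periodic group) is a group in which every element has finite order. The rational homology of such a group vanishes in degree one. If the group is locally finite, it vanishes in all positive degrees, that is, the group is \emph{rationally acyclic}. In degree two this is a form of Schur's theorem: if a group $E$ is locally finite modulo its centre, then the commutator subgroup of $E$ is periodic.

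For general torsion groups both statements are false. Adian \cite{Ad1} constructed non-abelian torsion-free central extensions of the free Burnside groups of large odd exponent, and Ashmanov and Ol'shanskii \cite{AO} showed that the Schur multipliers of these Burnside groups are free abelian of infinite rank. These examples rest on small cancellation theory, and they are not amenable \cite{Ad2}.

Amenable torsion groups lie between the two extremes. The elementary amenable ones are locally finite \cite{Chou}. Others were found by Grigorchuk \cite{Gr1,Gr2}, and further examples include the Gupta--Sidki groups \cite{GS,BKN} and the simple groups of Nekrashevych \cite{Ne2}. The homology of such groups can be large: the Schur multiplier of the first Grigorchuk group is an infinite elementary abelian $2$-group \cite{Gr3}. To our knowledge, however, no homology class of positive degree and infinite order has been found in any amenable torsion group. This leaves the following question.

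\begin{itemize}
\item[(Q)] Is every amenable torsion group rationally acyclic? In particular, if an amenable group is periodic modulo its centre, must its commutator subgroup be periodic?
\end{itemize}

In this paper we answer both parts of (Q) in the negative. Fix a prime $p$ and consider the Fuchsian group
$$W=\langle a,b\mid [a,b]^p\rangle ,$$
the fundamental group of a torus with one cone point. We show that $W$ has a quotient $G$ which is an amenable, residually finite $p$-group, such that
\begin{equation}\label{eq-intro1}
\QQ\cong H_2(W;\QQ)\longrightarrow H_2(G;\QQ)\quad\text{is injective}
\end{equation}
(Theorem \ref{thm-main}). The class is detected by a central extension of $G$ by $\ZZ$. We then use $G$ to build a finitely generated amenable $p$-group $B$ with
\begin{equation}\label{eq-intro2}
\dim_\QQ H_n(B;\QQ)=\infty\qquad\text{for all } n\geq 2
\end{equation}
(Theorem \ref{thm-all}). So degree one is the only positive degree in which vanishing holds. By the Baum--Connes isomorphism, $K_1(C^*(B))$ has infinite rank, whereas $K_1$ vanishes for every locally finite group.

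The difficulty in (\ref{eq-intro1}) is that the obvious ways of securing amenability and periodicity obstruct each other. The fundamental class of $W$ survives in the amenable quotient $\ZZ^2$, but it dies as soon as a non-trivial element of $\ZZ^2$ is given finite order. It also survives if we kill high powers of finitely many elements of $W$, but the resulting groups are far from amenable. We therefore move back and forth between $W$ and a metabelian quotient $\Wb$ of $W$, at the cost of passing to a wreath product with a finite $p$-group at each move. The first move, from $W$ to $\Wb$, gives finite order to finitely many prescribed elements and has amenable image. The second move, from $\Wb$ back to $W$, keeps finitely many prescribed relations. Both moves preserve the fundamental class. Since the order of an element and the existence of a F{\o}lner set are each witnessed by finitely many relations, the limit group is periodic and amenable.

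Some of the ingredients have well known precedents. The first move counts the lifts of a curve to a large finite cover. Such counts are used by Lackenby \cite{Lac} and by Ol'shanskii and Osin \cite{OO} to add high powers as relators to large groups. The second move uses the wreath recursion of a self-covering of the torus, in the sense of \cite{Ne1}. Approximation of amenable torsion groups by virtually solvable groups goes back to \cite{Gr2}, and amenable limits of hyperbolic groups appear in \cite{OOS}. What we add is a way of carrying a two-dimensional class through the whole process.

We begin in \S\ref{sec-prel} with some facts on wreath products and on $W$. The two moves are constructed in \S\ref{sec-moves} and combined in \S\ref{sec-two}. In \S\ref{sec-higher} we prove (\ref{eq-intro2}) and deduce the statement on $K$-theory. Finally, \S\ref{sec-branch} explains why the classical branch groups could not have provided an example.

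\section{Preliminaries on wreath products and Fuchsian groups}\label{sec-prel}

All groups are discrete, and $p$ is a fixed prime. A \emph{$p$-group} is a group, possibly infinite, in which the order of every element is a power of $p$. We write $[g,h]=ghg^{-1}h^{-1}$. Cohomology has trivial coefficients and is computed with normalized inhomogeneous cochains.

\begin{definition}
Let a group $P$ act on a compact totally disconnected space $X$. For a group $A$, let $C(X,A)$ be the group of locally constant maps $X\to A$, with the action $(gf)(x)=f(g^{-1}x)$. We put
$$A\wr_XP=C(X,A)\rtimes P ,$$
and call $g$ the \emph{top component} of $(f,g)$. A homomorphism $\lambda:A\to A'$ induces a homomorphism $\lambda\wr 1:A\wr_XP\to A'\wr_XP$. If $P$ is a finite $p$-group and $X$ is finite, we call $(P,X)$ a \emph{finite $p$-action}.
\end{definition}

The group $C(X,A)$ is a directed union of finite powers of $A$. Hence, if $A$ and $P$ are amenable $p$-groups, so is $A\wr_XP$. For finite $p$-actions $(Q,Y)$ and $(P,X)$ we use the standard identification
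$$(A\wr_YQ)\wr_XP=A\wr_{Y\times X}(Q\wr_XP),$$
and $(Q\wr_XP,Y\times X)$ is again a finite $p$-action.

Let $\mu$ be a $P$-invariant measure on $X$ which takes rational values on clopen sets. For a rational $n$-cochain $c$ on $A$, $n\geq1$, we define an $n$-cochain $c^\mu$ on $A\wr_XP$ by
\begin{multline}\label{eq-cmu}
c^\mu\big((f_1,g_1),\ldots,(f_n,g_n)\big)\\
=\int_X c\big(f_1(x),(g_1f_2)(x),\ldots,(g_1\cdots g_{n-1}f_n)(x)\big)\,d\mu(x).
\end{multline}
Invariance of $\mu$ shows that $c\mapsto c^\mu$ commutes with the coboundary. So it induces a linear map $H^n(A;\QQ)\to H^n(A\wr_XP;\QQ)$. If $X$ is finite and $\mu$ is the counting measure, we write $c^X$ for $c^\mu$. In this case the construction also works with integer coefficients.

Now let $U$ be a subgroup of finite index in a group $\Lambda$. Put $Y=\Lambda/U$, choose coset representatives $w_y$, and let $P$ be the image of $\Lambda$ in $\Sym(Y)$. We then have the Kaloujnine--Krasner homomorphism
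$$\kappa_U:\Lambda\to U\wr_YP,\qquad \kappa_U(g)=\big(y\mapsto w_y^{-1}g\,w_{g^{-1}y},\ g\big).$$

\begin{lemma}\label{lem-wreath}
The following formulas hold in cohomology.
\begin{enumerate}
\item $(\lambda\wr1)^*(c^\mu)=(\lambda^*c)^\mu$.
\item $(c^Y)^X=c^{Y\times X}$ for finite $X$ and $Y$.
\item Let $V_1,\ldots,V_r\subseteq X$ be disjoint clopen sets, and map $A^r$ to the functions which are constant on each $V_l$ and trivial elsewhere. Then the pull-back of $c^\mu$ to $A^r$ is $\sum_l\mu(V_l)\pr_l^*c$.
\item $\kappa_U^*(c^Y)=\cor_U^\Lambda(c)$ for every class $c$ on $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first three formulas hold for cochains, as one reads off from (\ref{eq-cmu}). In (4), the left hand side is the usual cochain formula for the corestriction; see \cite[III.9]{Br} for the latter.
\end{proof}

From now on we put
$$t=[a,b],\qquad W=\langle a,b\mid t^p\rangle .$$
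Let $\pi:W\to\ZZ^2$ be the abelianization, with $\pi(a)=e_1$ and $\pi(b)=e_2$. Let $\omega$ be the cocycle $(v,v')\mapsto v_1v_2'$ on $\ZZ^2$. Its class generates $H^2(\ZZ^2;\ZZ)$, and we put $u=\pi^*\omega\in H^2(W;\ZZ)$.

The group $W$ is a cocompact Fuchsian group of signature $(1;p)$. We recall the standard description of its subgroups of finite index (see \cite[Chapter 4]{ZVC}). Let $U\subseteq W$ have index $n$, and let $s$ be the number of fixed points of $t$ on $W/U$. The quotient $\Sigma_U$ of the hyperbolic plane by $U$ is a closed orientable surface. It is a branched cover of degree $n$ of the torus $\Sigma_W$, and its genus $g$ satisfies
\begin{equation}\label{eq-RH}
2g-2=(n-s)(1-1/p).
\end{equation}
Moreover, $U$ has a presentation
\begin{equation}\label{eq-pres}
U=\Big\langle a_1,b_1,\ldots,a_g,b_g,t_1,\ldots,t_s\ \Big|\ t_1^p,\ldots,t_s^p,\ \textstyle\prod_i[a_i,b_i]=t_1\cdots t_s\Big\rangle .
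\end{equation}
In particular $\Hom(U,\ZZ)=H^1(\Sigma_U;\ZZ)$. Since all stabilizers are finite, the natural map $H^*(\Sigma_U;\QQ)\to H^*(U;\QQ)$ is an isomorphism. Thus $H^2(W;\QQ)$ is one-dimensional and spanned by $u$. We orient $\Sigma_W$ so that $u$ is the image of its orientation class, and give $\Sigma_U$ the induced orientation.

\begin{lemma}\label{lem-cor}
Let $o_U\in H^2(U;\QQ)$ be the image of the orientation class of $\Sigma_U$. Then $\cor_U^W(o_U)=u$ in $H^2(W;\QQ)$.
\end{lemma}
\begin{proof}
We have $\res^W_U u=n\,o_U$, and $\cor^W_U\circ\res^W_U$ is multiplication by $n$.
\end{proof}

\begin{lemma}\label{lem-resp}
The element $t$ has order $p$, and $W$ is residually a finite $p$-group.
\end{lemma}
\begin{proof}
Send $a,b$ to the standard generators of the Heisenberg group over $\FF_p$. The image of $t$ has order $p$. So the kernel $S$ has $p$-power index and $s=0$, and it is a closed orientable surface group. Such groups are residually free \cite{Bau}, hence residually finite $p$-groups. If $N$ is normal of $p$-power index in $S$, then the intersection of its finitely many $W$-conjugates is normal of $p$-power index in $W$. The assertion follows.
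\end{proof}

\begin{lemma}\label{lem-form}
Let $\langle\cdot,\cdot\rangle$ be a unimodular alternating form on $\ZZ^{2g}$, and let $L$ be the kernel of a homomorphism $\ZZ^{2g}\to\ZZ^r$ with $r<g$. Then $\langle\alpha,\beta\rangle=1$ for some $\alpha,\beta\in L$.
\end{lemma}
\begin{proof}
The subgroup $L$ is a direct summand of rank greater than $g$. For every prime $q$, its image in $\FF_q^{2g}$ therefore has dimension greater than $g$ and is not isotropic. So the values of the form on $L$ have greatest common divisor $1$. By the normal form for integral alternating matrices \cite[Theorem IV.1]{New}, this greatest common divisor is itself a value.
\end{proof}

\section{Homomorphisms which preserve the fundamental class}\label{sec-moves}

In this section we construct the two moves described in the introduction. Put
$$K=\ker\pi,\qquad \Wb=W/[K,K],\qquad \Kb=K/[K,K].$$
The commutator subgroup of the free group on $a,b$ is generated by the conjugates of $[a,b]$ by the elements $a^ib^j$. Hence $K$ is generated by the elements
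$$t_v=a^{v_1}b^{v_2}\,t\,b^{-v_2}a^{-v_1},\qquad v\in\ZZ^2 .$$
It follows that $\Kb$ is abelian of exponent dividing $p$, and that $\Wb$ is metabelian. We write $\bar\pi:\Wb\to\ZZ^2$ for the induced map and put $\bar u=\bar\pi^*\omega$.

Let $m>1$ be a power of $p$, and let $T_m=(\ZZ/m)^2$ act on itself by translations. Define $f_a,f_b:T_m\to W$ by
$$f_a(x)=\begin{cases}a&\text{if }x_1=0,\\1&\text{otherwise,}\end{cases}\qquad
f_b(x)=\begin{cases}b&\text{if }x_2=0,\\1&\text{otherwise.}\end{cases}$$

\begin{lemma}\label{lem-psi}
There is a homomorphism $\psi_m:W\to W\wr_{T_m}T_m$ with $\psi_m(a)=(f_a,e_1)$ and $\psi_m(b)=(f_b,e_2)$. It has the following properties.
\begin{enumerate}
\item $\psi_m(t_v)$ has trivial top component, and its support is the single point $v$ modulo $m$.
\item Every element of $[K,K]$ lies in $\ker\psi_m$ for all sufficiently large $m$.
\item There is a homomorphism $\kappa_m:\ZZ^2\to\ZZ^2\wr_{T_m}T_m$ such that $(\pi\wr1)\circ\psi_m=\kappa_m\circ\pi$, and $\kappa_m^*(\omega^{T_m})=\omega$ in $H^2(\ZZ^2;\ZZ)$.
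\end{enumerate}
\end{lemma}
\begin{proof}
The function $f_a$ is invariant under translation by $e_2$, and $f_b$ under translation by $e_1$. Therefore the commutator of $(f_a,e_1)$ and $(f_b,e_2)$ is $([f_a,f_b],0)$. The function $[f_a,f_b]$ has the value $t$ at $0$ and is trivial elsewhere. So its $p$-th power is trivial, and $\psi_m$ is well defined. Conjugation gives (1).

By (1), $\psi_m(t_v)$ and $\psi_m(t_{v'})$ commute for $v\neq v'$ as soon as $v\not\equiv v'$ modulo $m$. Every element of $[K,K]$ is a finite product of conjugates of such commutators $[t_v,t_{v'}]$. This proves (2).

The map $(\pi\wr1)\circ\psi_m$ kills $t$, so $\kappa_m$ exists. The class of a $2$-cocycle $c$ on $\ZZ^2$ is determined by the integer $c(e_1,e_2)-c(e_2,e_1)$, which is $1$ for $\omega$. For $c=\kappa_m^*(\omega^{T_m})$, formula (\ref{eq-cmu}) gives
$$c(e_1,e_2)=\#\{x\in T_m: x_1=0,\ x_2=0\}=1,\qquad c(e_2,e_1)=0 .$$
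This proves (3).
\end{proof}

The first move makes finitely many given elements periodic.

\begin{proposition}\label{prop-down}
Let $H\subseteq W$ be finite. Then there are a finite $p$-action $(Q,Y)$ and a homomorphism $\theta:W\to\Wb\wr_YQ$ such that
\begin{enumerate}
\item $\theta^*(\bar u^Y)=u$ in $H^2(W;\QQ)$;
\item $\theta(h)$ has $p$-power order for every $h\in H$;
\item $\theta(h)$ has non-trivial top component for every $h\in H\setminus\{1\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $H\neq\emptyset$. Let $H_\infty$ be the set of elements of infinite order in $H$. By Lemma \ref{lem-resp} the other elements of $H$ have $p$-power order, so they satisfy (2) for any $\theta$. Put $M=8p|H|$.

We first choose a finite cover. By Lemma \ref{lem-psi}(1) we have $ata^{-1}\notin\langle t\rangle$. Hence Lemma \ref{lem-resp} gives a normal subgroup $N\subseteq W$ of $p$-power index such that, in $Q=W/N$,
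\begin{itemize}
\item every element of $H\setminus\{1\}$ is non-trivial,
\item every element of $H_\infty$ has order at least $M$,
\item the image of $\langle t\rangle$ is not normal, and in particular has order $p$.
\end{itemize}
Put $U=N\langle t\rangle$, $Y=W/U$ and $n=|Y|$. The group $Q$ acts faithfully on $Y$, because the point stabilizer has prime order and is not normal. The number $s$ of fixed points of $t$ on $Y$ is the index of $\langle t\rangle$ in its normalizer in $Q$. Thus $1\leq s\leq n/2$, and (\ref{eq-RH}) shows that the genus $g$ of $\Sigma_U$ satisfies
$$g>n/8 .$$

Next we consider the cycles of an element $h\in H_\infty$ on $Y$. If $wU$ lies on a cycle of length $k$, then $w^{-1}h^kw\in U$. Hence $h^{kp}\in N$, and so $k\geq M/p$. It follows that $h$ has at most $np/M$ cycles. For each $h\in H_\infty$ and each of its cycles we select one such element $w^{-1}h^kw$. This gives elements $y_1,\ldots,y_r\in U$ with
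$$r\leq |H|\,np/M=n/8<g .$$
We apply Lemma \ref{lem-form} to the cup product form on $H^1(\Sigma_U;\ZZ)=\Hom(U,\ZZ)$ and to the map given by evaluation at $y_1,\ldots,y_r$. We obtain a homomorphism $\lambda=(\alpha,\beta):U\to\ZZ^2$ with
\begin{equation}\label{eq-lambda}
\lambda(y_1)=\cdots=\lambda(y_r)=0,\qquad \lambda^*\omega=\alpha\cup\beta=o_U .
\end{equation}

We claim that $\lambda$ lifts to a homomorphism $\bar\lambda:U\to\Wb$. Use the presentation (\ref{eq-pres}), in which $s\geq1$, and note that $\lambda(t_j)=0$ for all $j$. Choose arbitrary lifts $\bar\lambda(a_i),\bar\lambda(b_i)$ of $\lambda(a_i),\lambda(b_i)$, and put
$$\bar\lambda(t_1)=\prod_i[\bar\lambda(a_i),\bar\lambda(b_i)],\qquad \bar\lambda(t_j)=1\quad(j\geq2).$$
Since $\bar\lambda(t_1)$ lies in $\Kb$, its $p$-th power is trivial. So all relations hold, and $\bar\pi\circ\bar\lambda=\lambda$.

Now put $\theta=(\bar\lambda\wr1)\circ\kappa_U$. By Lemma \ref{lem-wreath}, (\ref{eq-lambda}) and Lemma \ref{lem-cor},
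$$\theta^*(\bar u^Y)=\kappa_U^*\big((\lambda^*\omega)^Y\big)=\cor_U^W(o_U)=u ,$$
which is (1). For $h\in H_\infty$, the element $\kappa_U(h^{|Q|})$ has trivial top component, and its value at $y\in Y$ is $w_y^{-1}h^{|Q|}w_y$. This is conjugate in $U$ to a power of one of the $y_i$. Hence all values of $\theta(h^{|Q|})$ lie in $\Kb$, and $\theta(h)^{p|Q|}=1$. This proves (2). Finally, the top component of $\theta(h)$ is the image of $h$ in $Q$, which gives (3).
\end{proof}

The second move returns from $\Wb$ to $W$.

\begin{proposition}\label{prop-up}
Let $\Lambda$ be a finitely presented group, $(P,X)$ a finite $p$-action, and $\bar\varphi:\Lambda\to\Wb\wr_XP$ a homomorphism. Then there are a finite $p$-action $(P',X')$ and a homomorphism $\varphi:\Lambda\to W\wr_{X'}P'$ such that
\begin{enumerate}
\item $\varphi^*(u^{X'})=\bar\varphi^*(\bar u^X)$ in $H^2(\Lambda;\ZZ)$;
\item the top component of $\bar\varphi$ is the top component of $\varphi$ followed by a homomorphism $P'\to P$.
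\end{enumerate}
\end{proposition}
\begin{proof}
Write $\Lambda=F/\langle\!\langle R\rangle\!\rangle$ with $F$ free and $R$ finite. Lift $\bar\varphi$ to a homomorphism $\tilde\varphi:F\to W\wr_XP$. For $\rho\in R$, the element $\tilde\varphi(\rho)$ is a function $X\to[K,K]$. Only finitely many elements of $[K,K]$ occur in this way, so by Lemma \ref{lem-psi}(2) there is an $m$ for which $\psi_m$ kills all of them. Then $(\psi_m\wr1)\circ\tilde\varphi$ descends to a homomorphism
$$\varphi:\Lambda\to (W\wr_{T_m}T_m)\wr_XP=W\wr_{X'}P',$$
where $X'=T_m\times X$ and $P'=T_m\wr_XP$. Assertion (2) holds for the projection $P'\to P$.

By Lemma \ref{lem-psi}(3) we have
$$(\pi\wr1)\circ\varphi=(\kappa_m\wr1)\circ(\bar\pi\wr1)\circ\bar\varphi ,$$
as one checks on the generators of $\Lambda$. We pull back the class $\omega^{X'}=(\omega^{T_m})^X$ along both sides. The left hand side gives $\varphi^*(u^{X'})$. By Lemma \ref{lem-wreath}(1) and Lemma \ref{lem-psi}(3), the right hand side gives
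$$\bar\varphi^*\Big(\big(\bar\pi^*\kappa_m^*(\omega^{T_m})\big)^X\Big)=\bar\varphi^*(\bar u^X).\qedhere$$
\end{proof}

\section{The second homology of amenable $p$-groups}\label{sec-two}

We can now prove our main result.

\begin{theorem}\label{thm-main}
For every prime $p$, the group $W=\langle a,b\mid[a,b]^p\rangle$ has a quotient $G$ with the following properties.
\begin{enumerate}
\item $G$ is a $p$-group.
\item $G$ is amenable.
\item $G$ is residually finite.
\item There is a class $c\in H^2(G;\ZZ)$ whose pull-back to $W$ agrees with $u$ in $H^2(W;\QQ)$.
\end{enumerate}
In particular, $H_2(W;\QQ)\to H_2(G;\QQ)$ is injective, and $H_2(G;\ZZ)$ maps onto $\ZZ$.
\end{theorem}
\begin{proof}
Enumerate $W=\{w_1,w_2,\ldots\}$. We use the same letters for elements of $W$ and for their images in quotients. We construct finitely presented groups and surjections
$$W=\Lambda_0\to\Lambda_1\to\Lambda_2\to\cdots,$$
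together with finite $p$-actions $(P_n,X_n)$ and homomorphisms $\varphi_n:\Lambda_n\to W\wr_{X_n}P_n$. Let $q_n:\Lambda_n\to P_n$ be the top component of $\varphi_n$, and put $c_n=\varphi_n^*(u^{X_n})\in H^2(\Lambda_n;\ZZ)$. For $n\geq1$ we require:
\begin{itemize}
\item[(a)] $w_n$ has $p$-power order in $\Lambda_n$.
\item[(b)] There is a finite non-empty set $F_n\subseteq\Lambda_n$ with $|sF_n\cap F_n|\geq(1-\frac1n)|F_n|$ for $s=a,b$.
\item[(c)] Either $w_n=1$ in $\Lambda_n$, or $q_n(w_n)\neq1$. Moreover, $q_{n-1}$ is the composite of $\Lambda_{n-1}\to\Lambda_n$, the map $q_n$, and a homomorphism $P_n\to P_{n-1}$.
\item[(d)] The pull-back of $c_n$ to $\Lambda_{n-1}$ agrees with $c_{n-1}$ in $H^2(\Lambda_{n-1};\QQ)$.
\end{itemize}

We start with $P_0$ trivial, $X_0$ a point and $\varphi_0$ the identity, so that $c_0=u$. Suppose that the data for $n-1$ are given. Write
$$\varphi_{n-1}(w_n)=(f,g),\qquad \varphi_{n-1}(w_n)^{|P_{n-1}|}=(f',1),$$
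and let $H\subseteq W$ be the finite set of all values of $f$ and $f'$. Choose $\theta:W\to\Wb\wr_YQ$ for $H$ as in Proposition \ref{prop-down}, and put
$$\bar\varphi=(\theta\wr1)\circ\varphi_{n-1}:\Lambda_{n-1}\to\Wb\wr_XP,$$
where $X=Y\times X_{n-1}$ and $P=Q\wr_{X_{n-1}}P_{n-1}$. By Lemma \ref{lem-wreath} and Proposition \ref{prop-down}(1),
\begin{equation}\label{eq-step}
\bar\varphi^*(\bar u^X)=\varphi_{n-1}^*\big((\theta^*(\bar u^Y))^{X_{n-1}}\big)=c_{n-1}\quad\text{in }H^2(\Lambda_{n-1};\QQ).
\end{equation}
Proposition \ref{prop-down}(2), applied to the values of $f'$, shows that the order $e$ of $\bar\varphi(w_n)$ is a power of $p$. If $e>1$, then $g\neq1$ or some value of $f$ is non-trivial. In both cases the top component of $\bar\varphi(w_n)$ in $P$ is non-trivial, by Proposition \ref{prop-down}(3).

The image of $\bar\varphi$ is virtually metabelian, hence amenable. So it contains a finite non-empty set $F$ with $|\bar\varphi(s)F\cap F|\geq(1-\frac1n)|F|$ for $s=a,b$. Choose a preimage $\tilde x\in\Lambda_{n-1}$ of each $x\in F$. Let $\Lambda_n$ be the quotient of $\Lambda_{n-1}$ by the finitely many relations
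$$w_n^e=1,\qquad s\tilde x=\tilde y\quad(s\in\{a,b\},\ x,y\in F,\ \bar\varphi(s)x=y).$$
All of them hold under $\bar\varphi$, so $\bar\varphi$ descends to $\Lambda_n$. Condition (a) is clear. Condition (b) holds for $F_n=\{\tilde x:x\in F\}$, whose elements remain distinct in $\Lambda_n$. We now apply Proposition \ref{prop-up} to the descended map $\Lambda_n\to\Wb\wr_XP$ and obtain $(P_n,X_n)$ and $\varphi_n$. Part (1) of that proposition and (\ref{eq-step}) give (d). Part (2) gives (c), since $w_n=1$ in $\Lambda_n$ if $e=1$. This completes the induction.

Let $G=\varinjlim\Lambda_n$. By (a), $G$ is a $p$-group. Let $\nu_n$ be the image in $G$ of the uniform probability measure on $F_n$. Push-forward does not increase $\ell^1$-distances, so (b) gives $\|s\nu_n-\nu_n\|_1\leq2/n$ for $s=a,b$. Hence $G$ is amenable by Reiter's criterion. By the second half of (c), every $q_n$ factors through $G$. By the first half, these maps separate the elements of $G$. So $G$ is residually finite.

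Finally, each $c_n$ defines a homomorphism $H_2(\Lambda_n;\ZZ)\to\ZZ$. Such a homomorphism depends only on the rational class of $c_n$, so by (d) these homomorphisms are compatible. Since homology commutes with direct limits, they define a homomorphism $H_2(G;\ZZ)\to\ZZ$. By the universal coefficient theorem it is given by a class $c\in H^2(G;\ZZ)$. The pull-back of $c$ to $W$ has the same values on $H_2(W;\ZZ)$ as $c_0=u$, which proves (4). The last assertions follow because $u$ spans $H^2(W;\QQ)\cong\QQ$.
\end{proof}

\begin{corollary}\label{cor-schur}
For every prime $p$ there is a finitely generated amenable group $E$ with an infinite cyclic central subgroup $Z$ such that $E/Z$ is a residually finite $p$-group and $E$ contains a commutator of infinite order.
\end{corollary}
\begin{proof}
Let $1\to Z\to E\to G\to1$ be the central extension given by $c$, and let $\tilde a,\tilde b\in E$ be lifts of $a,b$. Then $[\tilde a,\tilde b]^p\in Z$. If this element were trivial, then $W\to G$ would lift to $E$, and the pull-back of $c$ to $W$ would vanish. This contradicts Theorem \ref{thm-main}(4). So $[\tilde a,\tilde b]$ has infinite order.
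\end{proof}

\section{Homology in higher degrees and $K$-theory}\label{sec-higher}

In this section $G$ is the group of Theorem \ref{thm-main}. It is infinite, since $H_2(G;\QQ)\neq0$. Powers of $G$ have non-zero homology in even degrees. To reach odd degrees we combine $H_2(G;\QQ)$ with a one-dimensional class with twisted coefficients, which comes from a Schreier graph with more than one end.

Let $\Lambda=(\bigoplus_G\ZZ/p)\rtimes G$ be the lamplighter group over $G$. It is an amenable $p$-group, and it acts on $\Omega=G\times\ZZ/p$ by
$$(f,g)\cdot(h,i)=(gh,\,i+f(gh)).$$
Let $M$ be the $\Lambda$-module of all functions $\Omega\to\QQ$ with finite range.

\begin{lemma}\label{lem-flux}
We have $H_1(\Lambda;M)\neq0$.
\end{lemma}
\begin{proof}
We use the bar complex, with
$$\partial([g]\otimes m)=gm-m,\qquad \partial([g|h]\otimes m)=[g]\otimes hm-[gh]\otimes m+[h]\otimes m .$$
Put $D=G\times\{0\}$. For each $g\in\Lambda$ there are only finitely many $x\in\Omega$ with $1_D(gx)\neq1_D(x)$. So
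$$\Phi([g]\otimes m)=\sum_{x\in\Omega}\big(1_D(gx)-1_D(x)\big)m(x)$$
defines a linear form on $1$-chains. Substituting $hx$ for $x$ in $\Phi([g]\otimes hm)$ shows that $\Phi$ vanishes on boundaries.

Since $G$ is infinite, there are distinct elements $1=g_0,g_1,g_2,\ldots$ of $G$ with $g_{j+1}g_j^{-1}\in\{a^{\pm1},b^{\pm1}\}$. Define distinct points $x_j\in\Omega$, $j\in\ZZ$, by
$$x_j=(g_{-j},0)\quad(j\leq0),\qquad x_j=(g_{j-1},1)\quad(j\geq1).$$
Then $x_{j+1}=s_jx_j$, where $s_j$ lies in the finite set $S\subseteq\Lambda$ consisting of $a^{\pm1}$, $b^{\pm1}$ and the generator of the lamp at $1\in G$. Put $V_s=\{x_j:s_j=s\}$ and
$$z=\sum_{s\in S}[s]\otimes1_{V_s}.$$
Both the sets $V_s$ and the sets $sV_s$ partition $\{x_j:j\in\ZZ\}$, so $z$ is a cycle. Finally,
$$\Phi(z)=\sum_{j\in\ZZ}\big(1_D(x_{j+1})-1_D(x_j)\big)=-1 .\qedhere$$
\end{proof}

\begin{proposition}\label{prop-three}
There is a finitely generated amenable $p$-group $\Gamma$ with $H_3(\Gamma;\QQ)\neq0$.
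\end{proposition}
\begin{proof}
Let $N$ be the group of all functions $\Omega\to G$ with finite range. It is the directed union, over the finite partitions of $\Omega$, of finite powers of $G$. Hence $N\rtimes\Lambda$ is an amenable $p$-group. Since $H_1(G;\QQ)=0$, the K\"unneth formula gives $H_2(G^k;\QQ)=H_2(G;\QQ)^k$. Passing to the limit, we get isomorphisms of $\Lambda$-modules
$$H_1(N;\QQ)=0,\qquad H_2(N;\QQ)\cong M\otimes H_2(G;\QQ).$$
In the Lyndon--Hochschild--Serre spectral sequence of $N\rtimes\Lambda$ we therefore have
$$E^2_{1,2}=H_1(\Lambda;M)\otimes H_2(G;\QQ)\neq0$$
by Lemma \ref{lem-flux}. No differential leaves this position, for degree reasons. The incoming differentials start at $E^2_{3,1}=0$ and at $E^3_{4,0}$, and the latter vanishes because the extension splits. So $H_3(N\rtimes\Lambda;\QQ)\neq0$. A non-zero class is supported on some finitely generated subgroup $\Gamma$.
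\end{proof}

To obtain infinitely many independent classes in a single finitely generated group, we place copies of these classes on cylinder sets of a full shift. Cylinder sets play a similar role in the $K$-theory of crossed products by shifts; see \cite[\S 3]{CEL}.

Put $A=G\times\Gamma$, and let $G$ act on $X=\{0,1\}^G$ by the shift. For $h\in A$ and a clopen set $V\subseteq X$, let $h_V\in C(X,A)$ be equal to $h$ on $V$ and trivial elsewhere. We define
$$B\subseteq A\wr_XG$$
to be the subgroup generated by $G$ and by the functions which depend only on the coordinate at $1\in G$. These functions form a copy of $A\times A$, so $B$ is a finitely generated amenable $p$-group. Let $\gamma_k(A)$ denote the lower central series of $A$.

\begin{lemma}\label{lem-cylinder}
The subgroup $\gamma_k(A)$ has finite index in $A$. If $V\subseteq X$ is defined by prescribing $k\geq1$ coordinates, then $h_V\in B$ for all $h\in\gamma_k(A)$.
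\end{lemma}
\begin{proof}
A finitely generated nilpotent torsion group is finite, which gives the first assertion. The second holds for $k=1$, by conjugation with elements of $G$. It follows by induction for all $k$ from $[h_V,h'_{V'}]=[h,h']_{V\cap V'}$.
\end{proof}

\begin{theorem}\label{thm-all}
For every prime $p$, the finitely generated amenable $p$-group $B$ satisfies $\dim_\QQ H_n(B;\QQ)=\infty$ for all $n\geq2$.
\end{theorem}
\begin{proof}
Choose $z_2\in H_2(A;\QQ)$, $z_3\in H_3(A;\QQ)$ and cohomology classes $c,d$ on $A$ with $\langle c,z_2\rangle=\langle d,z_3\rangle=1$. Write $n=2i+3j$ with $i\geq0$ and $j\in\{0,1\}$, and put $r=i+j$. Let $z\in H_n(A^r;\QQ)$ be the cross product of $i$ copies of $z_2$ and $j$ copies of $z_3$.

For rational $\tau\in(0,1)$, let $\mu_\tau$ be the product measure on $X$ in which each coordinate equals $1$ with probability $\tau$. Put
$$\eta_\tau=(c^{\mu_\tau})^i\cup(d^{\mu_\tau})^j\in H^n(A\wr_XG;\QQ).$$

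Fix distinct elements $g_1,g_2,\ldots$ of $G$, and let $k\geq0$. For $1\leq l\leq r$, let $V_l$ be the set of $x\in X$ whose coordinate at $g_l$ is $1$ and whose coordinates at the other elements of $\{g_1,\ldots,g_r\}$ are $0$. For $l=1$ we require in addition that the coordinates at $g_{r+1},\ldots,g_{r+k}$ are $1$. These sets are disjoint, and
$$\prod_{l=1}^r\mu_\tau(V_l)=\big(\tau(1-\tau)^{r-1}\big)^r\,\tau^k .$$
They define a homomorphism $\iota_k:A^r\to A\wr_XG$. By Lemma \ref{lem-cylinder}, $\iota_k$ maps the finite index subgroup $\gamma_{r+k}(A)^r$ into $B$. The inclusion of a subgroup of finite index is surjective on rational homology. So there is a class $\xi_k\in H_n(B;\QQ)$ whose image in $H_n(A\wr_XG;\QQ)$ is $(\iota_k)_*z$.

By Lemma \ref{lem-wreath}(3),
$$\iota_k^*\eta_\tau=\Big(\sum_l\mu_\tau(V_l)\pr_l^*c\Big)^i\cup\Big(\sum_l\mu_\tau(V_l)\pr_l^*d\Big)^j .$$
A monomial in this product can pair non-trivially with $z$ only if it contains exactly one factor $c$ in each of the first $i$ coordinates and, when $j=1$, the factor $d$ in the last one. Hence
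$$\langle\eta_\tau|_B,\xi_k\rangle=i!\,\big(\tau(1-\tau)^{r-1}\big)^r\,\tau^k .$$
If a finite sum $\sum_k\lambda_k\xi_k$ vanishes, then the polynomial $\sum_k\lambda_k\tau^k$ vanishes at every rational $\tau\in(0,1)$, so all $\lambda_k$ are zero. Thus the classes $\xi_k$ are linearly independent.
\end{proof}

\begin{corollary}\label{cor-K}
The groups $K_0(C^*(B))$ and $K_1(C^*(B))$ both have infinite rank.
\end{corollary}
\begin{proof}
A countable amenable group satisfies the Baum--Connes conjecture \cite{HK}. The equivariant Chern character \cite{Lueck} then gives
$$K_i(C^*(B))\otimes\CC\cong\bigoplus_{(g)}\ \bigoplus_{n\equiv i\ \mathrm{mod}\ 2}H_n(Z_B(g);\CC),$$
where $(g)$ runs through the conjugacy classes of elements of finite order and $Z_B(g)$ is the centralizer. The summands with $g=1$ are infinite-dimensional for $n\geq2$ by Theorem \ref{thm-all}.
\end{proof}

\section{The case of branch groups}\label{sec-branch}

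The classical amenable torsion groups are also defined by wreath recursions, but these recursions start from virtually free groups and not from a Fuchsian group. We show that this accounts for the difference.

Let $F$ be a virtually free group, and let $\psi:F\to F\wr_XS$ be a homomorphism with $X$ and $S$ finite. Iteration gives homomorphisms $\psi^n:F\to F\wr_{X^n}S_n$, where $S_n$ is the $n$-fold iterated wreath product of $S$. Let $\rho:F\to L$ be a surjection such that $\psi$ descends to an injective homomorphism $\psi_L:L\to L\wr_XS$.

\begin{proposition}\label{prop-branch}
Suppose that $L$ is a torsion group, that $\ker\rho=\bigcup_n\ker\psi^n$, and that $\psi_L^n(L)$ has finite index in $L\wr_{X^n}S_n$ for all $n$. Then $L$ is rationally acyclic.
\end{proposition}
\begin{proof}
Let $z\in H_k(L;\QQ)$ with $k>0$. Since $L=\varinjlim\psi^n(F)$, the class $z$ comes from $\psi^n(F)$ for some $n$. Identify $L$ with $\psi_L^n(L)$, and let $F_n\subseteq F\wr_{X^n}S_n$ be its preimage under $\rho\wr1$. Then $\psi^n(F)\subseteq F_n$, so $z$ comes from $F_n$.

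The subgroup $F_n$ has finite index. It therefore contains $R^{X^n}$ for some free subgroup $R$ of finite index in $F$, and $z$ comes from $R^{X^n}$. The map $R^{X^n}\to L$ factors through $\rho(R)^{X^n}$. As $R$ is free and $\rho(R)$ is periodic, $R\to\rho(R)$ is zero on rational homology in positive degrees. By the K\"unneth formula the same holds for $R^{X^n}\to\rho(R)^{X^n}$. Hence $z=0$.
\end{proof}

\begin{example}
Let $p$ be odd and $F=\langle x\rangle*\langle y\rangle=\ZZ/p*\ZZ/p$. Let $\psi(x)$ be a cyclic permutation of $p$ points, and let $\psi(y)=(x,x^{-1},1,\ldots,1,y)$. This recursion defines the Gupta--Sidki $p$-group $L$ \cite{GS}. The index condition holds because $L$ is a regular branch group \cite{BGS}.

If $w\in F$ has $\ell$ syllables, then each value of $\psi(w)$ has at most $(\ell+1)/2$ syllables. So for large $n$ all values of $\psi^n(w)$ lie in $\langle x\rangle\cup\langle y\rangle$. Both of these subgroups inject into $L$, which gives the condition on $\ker\rho$. Thus the Gupta--Sidki groups are rationally acyclic.
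\end{example}

Our construction gives no bound on the growth of $G$, because the F{\o}lner sets are taken from virtually metabelian groups. It also does not make the extension $E$ of Corollary \ref{cor-schur} torsion-free, as Adian's examples are. We leave these two points open.

\begin{question}
Is every torsion group of subexponential growth rationally acyclic? Is there a non-abelian torsion-free amenable group which is periodic modulo an infinite cyclic central subgroup?
\end{question}

\end{document}
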